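\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{{\mathbb T}^3}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\gm}{\gamma}
\newcommand{\sg}{\sigma}
\newcommand{\vep}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\one}{{\bf 1}}
\newcommand{\lap}{\lessapprox}
\newcommand{\hh}{\tilde h}

\title{\Large Eventual regularity and exponential convergence to equilibrium for the spatially inhomogeneous Boltzmann equation for Fermi-Dirac particles}
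\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Boltzmann equation for Fermi-Dirac particles on the three-dimensional torus, for cutoff hard potentials with exponent $0<\gm<1/2$. In this range the equation is energy-supercritical. For every initial datum of finite energy we prove that there is a global weak solution which, after a finite time, decays faster than every power of the velocity and converges exponentially, in weighted sup norms, to the equilibrium with the initial mass, momentum and energy. The same holds for every global solution that is rapidly decreasing on bounded time intervals. No smallness, temperature condition or time-uniform a priori bound is assumed. The proof is based on an iteration on the part of the solution lying above a polynomial barrier. An entropy inequality for this part shows that it moves almost freely, and collisions with slow particles then destroy it.
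\end{abstract}

\section{Introduction}

The quantum Boltzmann equation of Nordheim and Uehling-Uhlenbeck is expected to drive an isolated gas of fermions from an arbitrary state to a Fermi-Dirac equilibrium. In this paper we prove this, with an exponential rate, for a spatially inhomogeneous gas in the periodic box $\T=\R^3/\mathbb Z^3$ and a range of hard potentials. The equation reads
\[
\cT f:=\partial_tf+v\cdot\nabla_xf=Q(f),\qquad (t,x,v)\in(0,\infty)\times\T\times\R^3,\tag{BFD}
\]
where $0\le f\le1$ and
\begin{gather*}
Q(f)=\int_{\R^3\times{\mathbb S}^2}B(v-v_*,\sg)\Pi(f)\dd\sg\dd v_*,\qquad \Pi=\Pi^+-\Pi^-,\\
\Pi^+(f)=f'f_*'(1-f)(1-f_*),\qquad \Pi^-(f)=ff_*(1-f')(1-f_*').
\end{gather*}
Here $f_*,f',f_*'$ are the values of $f(t,x,\cdot)$ at $v_*$ and at $v',v_*'=\frac12(v+v_*\pm|v-v_*|\sg)$. The kernel $B(z,\sg)$ is a Borel function of $|z|$ and $\cos\theta=z\cdot\sg/|z|$, even in $\sg$. We assume that for some $b_0,b_1>0$
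\[
b_0|z|^\gm\le B(z,\sg)\le b_1|z|^\gm,\qquad 0<\gm<1/2.\tag{A}
\]
These are the exponents $\gm=1-4/s$ of the potentials $|x|^{-s}$ with $4<s<8$.

Let $\vv=(1+|v|^2)^{1/2}$ and $\|f\|_{L^1_s}=\iint|f|\vv^s\dd v\dd x$. The entropy and its dissipation are
\begin{gather*}
S(f)=-\iint\big(f\log f+(1-f)\log(1-f)\big)\dd v\dd x,\\
D(f)=\frac14\int B(\Pi^+-\Pi^-)\log\frac{\Pi^+}{\Pi^-}\ \ge\ \int B\big(\sqrt{\Pi^+}-\sqrt{\Pi^-}\big)^2,
\end{gather*}
the last integrals being taken in $(x,v,v_*,\sg)$. By a theorem of Lu \cite{Lu01}, a nonzero $F\in L^1_2(\R^3)$ with $0\le F\le1$ and $\Pi(F)=0$ a.e.\ is either the indicator of a ball or
\begin{equation}\label{FD}
F(v)=\frac{ae^{-b|v-v_0|^2}}{1+ae^{-b|v-v_0|^2}},\qquad a,b>0.
\end{equation}
These functions are the equilibria. For each nonzero $f_0\in L^1_2$ with $0\le f_0\le1$, exactly one of them has the mass, momentum and energy of $f_0$.

For spatially homogeneous solutions, Lu \cite{Lu01} proved weak convergence to equilibrium and Lu and Wennberg \cite{LW} proved strong convergence at high temperature. Liu and Lu \cite{LL} removed the temperature condition for kernels that dominate a completely positive one. They asked for a rate, and pointed out that nothing beyond existence was known for inhomogeneous solutions with general data. In the homogeneous case, rates for a small quantum parameter are now given in \cite{BL}, and lower bounds in \cite{AP}.

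For inhomogeneous data, existence goes back to Dolbeault \cite{Do} and Lions \cite{Lions}, and solutions close to equilibrium are studied in \cite{OW,Li}. Golding and Henderson \cite{GH} recently constructed large smooth solutions of the Landau-Fermi-Dirac equation with Coulomb potential. Their bounds grow in time, and they leave the long-time behaviour open. For the classical Boltzmann equation, the rates of convergence for large data in \cite{DV,GMM,HJKLP} assume bounds on the solution that are uniform in $t$ and $x$. Unconditional pointwise bounds have been obtained in one space dimension \cite{Zhu}.

The exclusion principle does not by itself supply such bounds. For $B=|z|^\gm$ the equation in $\R^3$ is invariant under $f\mapsto f(R^{3+\gm}t,R^{2+\gm}x,v/R)$, which preserves $0\le f\le1$ and multiplies the energy by $R^{-1-3\gm}$. Thus a small, dense and hot cloud with very little energy can be strongly nonlinear. Moreover, on the torus, energy might be stored for ever in thin fast beams.

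\medskip
\noindent{\bf Definition of solutions.} {\it A weak solution of Eq.(BFD) is a distributional solution with $0\le f\le1$ and $\sup_t\|f(t)\|_{L^1_2}<\infty$. It is called rapidly decreasing, or an $\infty$-solution, if $\vv^kf$ is bounded on bounded time intervals for every $k$.

For $n\in\mathbb N$, an $n$-solution is a solution $0\le f\le1$, vanishing for $|v|>n$, of the equation with the kernel
\[
B_n=B\,\one_{\{\max(|v|,|v_*|,|v'|,|v_*'|)\le n\}}.
\]
A limit solution with datum $f_0$ is a weak-$*$ limit in $L^\infty$, along some sequence $n\to\infty$, of the $n$-solutions with data $f_0\one_{\{|v|\le n\}}$.}

\medskip
Our main results are the following. Pointwise inequalities are meant almost everywhere.

\begin{theorem}\label{main}
Suppose $B$ satisfies {\rm(A)}. Let $f_0\in L^1_2(\T\times\R^3)$ be nonzero with $0\le f_0\le1$, and let $F$ be the equilibrium with the same mass, momentum and energy. Then limit solutions with datum $f_0$ exist and are weak solutions of Eq.(BFD).

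Let $f$ be any limit solution, or any global rapidly decreasing solution, with datum $f_0$. Then there is $T<\infty$ such that for every $k\ge0$
\begin{equation}\label{decay}
|f(t,x,v)-F(v)|\le C_k\,e^{-\lambda(t-T)}\vv^{-k},\qquad t\ge T.
\end{equation}
Here $\lambda>0$ depends only on $B,F$, and $C_k$ only on $B,F,k$. For $t\ge T$ the solution has the mass, momentum and energy of $f_0$.
\end{theorem}

\begin{theorem}\label{reg}
Suppose $B$ satisfies {\rm(A)}. Let $F$ be of the form \eqref{FD} and let $E_0<\infty$. There are $\vep>0$ and constants $C_k$ with the following property. If $4\le n\le\infty$ and $f$ is an $n$-solution on $[0,7]$ with
\begin{equation}\label{hyp}
\sup_t\|f(t)\|_{L^1_2}\le E_0,\qquad\int_0^7\|f(t)-F\|_{L^1}\dd t\le\vep,
\end{equation}
then $f\le C_k\vv^{-k}$ on $[6,7]\times\T\times\R^3$ for every $k$.
\end{theorem}

\begin{remark}
To our knowledge, Theorem \ref{main} is the first unconditional rate of convergence for general data for a three-dimensional inhomogeneous Boltzmann equation with hard potentials in an isolated system. Note that \eqref{hyp} allows a fixed amount of energy to sit at arbitrarily high speeds.
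\end{remark}

\begin{remark}
The range $1/2\le\gm\le1$, and in particular hard spheres, is not covered. The time $T$ and the rate $\lambda$ come from compactness arguments. We make no claim about regularity or uniqueness before $T$, nor about weak solutions outside the two classes above.
\end{remark}

The proof of Theorem \ref{reg} considers the excess $h=(f-A\vv^{-7/2})_+$. Collisions within $h$ may be very frequent, but they do not increase its mass. Since $h$ solves Eq.(BFD) up to a small source, it has a small entropy production of its own, and this forces most of it to be in free flight. Freely moving particles cannot avoid the slow ones. Once scattered by them they are too spread out to be recaptured, and after a second scattering they lie below a slightly higher barrier.

The iteration follows the pattern of De Giorgi \cite{DG}. Comparing gain and loss through the entropy dissipation is an idea of DiPerna and Lions \cite{DL}. We also use a count of the lines through a point, as in Bourgain \cite{Bo}, a double Duhamel expansion, as in Guo \cite{Guo}, and the positivity of a quartic integral found by Liu and Lu \cite{LL}.

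The iteration is carried out in Section 2, and Section 3 completes the proof of Theorem \ref{reg}. Section 4 deals with existence. Theorem \ref{main} is proved in Section 5.

\section{Tail Estimates}

For $n$-solutions, $Q$, $D$ and the integrals $\Gamma,\Lambda$ below are formed with $B_n$. No constant depends on $n$. We write $Q(f)=(1-f)\Gamma(f)-f\Lambda(f)$, where
\[
\Gamma(f)=\int Bf'f_*'(1-f_*)\dd\sg\dd v_*,\qquad\Lambda(f)=\int Bf_*(1-f')(1-f_*')\dd\sg\dd v_*,
\]
and we put
\[
W(v)=\vv^{-7/2},\qquad\rho[a]=\int a\dd v,\qquad\nu[a]=\int a\vv^\gm\dd v.
\]
Note that $\nu[W]<\infty$. Let $Q^+(a,b)=\int|v-v_*|^\gm a'b_*'\dd\sg\dd v_*=Q^+(b,a)$. Carleman's representation is
\begin{equation}\label{carl}
Q^+(a,b)(v)=4\int_{\R^3}\frac{a(w)}{|v-w|}\int_{E_{v,w}}|w-w_*|^{\gm-1}b(w_*)\dd w_*\dd w,
\end{equation}
where $E_{v,w}$ is the plane through $v$ orthogonal to $v-w$. On this plane $|w-w_*|\ge\max\{|v-w|,|v-w_*|\}$.

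\begin{lemma}\label{gain}
Let $0\le a,b\le1$ be functions of $v$.
\begin{enumerate}
\item[(1)] $Q^+(a,a)\le C\nu[a]$. This holds for every exponent $\gm\in[0,1]$.
\item[(2)] $Q^+(a,b)\le C\rho[a]^{(1+\gm)/3}\sup_E\int_Eb$, the supremum being over planes.
\item[(3)] If $a\le AW$, then $Q^+(a,a)\le CA\vv^{1+\gm}W(v)\int a(w)|v-w|^{-1}\dd w$. In particular $Q^+(W,W)\le C\vv^\gm W$.
\item[(4)] For $0\le\kappa\le1/2$, $\int|Q(a)-Q(b)|\vv^\kappa\dd v\le C\nu[|a-b|\vv^\kappa]\,\nu[(a+b)\vv^\kappa]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By symmetry we may restrict \eqref{carl} to $|w_*-v|\le|w-v|$. Where $|w_*-v|\le2|w|$, bound $a(w_*)$ by $1$. Then $w_*$ ranges over a disc of radius $r=\min\{|w-v|,2|w|\}$, and $|w-v|^{\gm-2}r^2\le C|w|^\gm$. Where $|w_*-v|>2|w|$, exchange the roles of $w,w_*$ and bound $a(w)$ by $1$. Now $w$ ranges over a disc of radius at most $|w_*-v|$, and $|w_*-v|\le2|w_*|$.

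(2) Use \eqref{carl} and $\int a(w)|v-w|^{\gm-2}\dd w\le C\rho[a]^{(1+\gm)/3}$.

(3) By symmetry and conservation of energy we may restrict to $|w_*|\ge|v|/\sqrt2$. The planar integral is then at most $CA\vv^{1+\gm}W(v)$, as one sees by splitting at $|w-w_*|=\vv$.

(4) Let $m=\max\{a,b\}$. Then $|\Pi(a)-\Pi(b)|$ is bounded by a sum of terms, each containing $|a-b|$ at one of the four velocities, say $u$. The other factor is either $m$ at the collision partner of $u$, or the product of $m$ at the two remaining velocities. With $z=v-v_*$ we have $|z|^\gm\vv^\kappa\le|z|^\gm\la u\ra^\kappa+|z|^{\gm+\kappa}$. Rename $u$ as $v$. Terms of the first kind are estimated directly, and those of the second kind by (1).
\end{proof}

In particular $\Gamma(a)\le C\nu[a]$, and clearly $\Lambda(a)\le C\vv^\gm\nu[a]$. For $\phi\ge0$ and $R\ge1$, a change of variables and H\"older's inequality give
\begin{gather}
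\int_{|v|\le R}\phi(x-sv)\dd v\le C(R+|s|^{-1})^3\|\phi\|_{L^1(\T)},\label{d1}\\
\int_0^L\!\!\int_{|v|\le R}\phi(t-s,x-sv)\dd v\dd s\le C_LR^3\|\phi\|_{L^5((t-L,t)\times\T)}.\label{d2}
\end{gather}

In the rest of this section and in the next, $f$ is as in Theorem \ref{reg}, and $C,c>0$ depend only on $B,F,E_0$. For a number $a\ge0$ let $f_a=\min\{f,aW\}$ and $f^a=f-f_a$. If $a\le b$, expanding $f'f_*'$ gives
\begin{equation}\label{split}
(1-f)\Gamma(f)\le\Gamma_b+CQ^+(f_a,f_a)+Cb\,Q^+(f^a,W),
\end{equation}
where $\Gamma_b=\int B(f^b)'(f^b)_*'(1-f)(1-f_*)\dd\sg\dd v_*\le C\nu[f^b]$. Let $\Lambda_1$ be the part of $\Lambda(f)$ with $|v_*|\le1$ and $|\cos\theta|\le1/2$. For such collisions, if $|v|\ge100$,
\begin{equation}\label{special}
|v|/3\le|v'|,|v_*'|\le0.89|v|.
\end{equation}

\begin{lemma}\label{loss}
(1) For $100\le|v|\le n$ and $a\ge0$,
\[
\Lambda_1(v)\ge|v|^\gm\Big(c\int_{|w|\le1}f\dd w-CaW(v)-C|v|^{-2}\int_{|w|\ge|v|/3}f^a\dd w\Big).
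\]
(2) Let $Z(t,x)=\int_0^1\int_{|v|\le1}\nu[f](t-s,x-sv)\dd v\dd s$. If $\vep$ is small, then $\int_{|v|\le1}f\dd v\ge ce^{-CZ}$ for $t\ge1$.
\end{lemma}

\begin{proof}
(1) By \eqref{special}, $B_n=B\ge c|v|^\gm$ for these collisions. Use $(1-f')(1-f_*')\ge1-f'-f_*'$ and $f\le aW+f^a$. By Carleman's change of variables, the distributions of $v'$ and $v_*'$ have densities at most $C|v|^{-2}$.

(2) For $|v|\le1$ and $2\le|v_*|\le3$, the distributions of $v_*,v',v_*'$ are uniformly absolutely continuous. So there is $\vep_1>0$ such that $\Gamma(f)\ge c$ on $|v|\le1$ whenever $\rho[|f-F|](t,x)\le\vep_1$. This fails on a set of $(t,x)$ of measure at most $\vep/\vep_1$. For $|v|\le1$, Duhamel's formula gives
\[
f(t,x,v)\ge\exp\Big(-C\int_0^1\nu[f](t-s,x-sv)\dd s\Big)\int_{1/2}^1\Gamma(f)(t-s,x-sv,v)\dd s.
\]
By \eqref{d1}, the last integral is at least $c$ on three quarters of the unit ball. By Chebyshev's inequality, the exponential is at least $e^{-CZ}$ on three quarters of it.
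\end{proof}

We now set up the iteration. Fix $A_0\ge3$ with $F\le A_0W$. Let $\alpha\in(0,1/4]$ be a number depending only on $\gm$, to be chosen at the end, and put
\[
A_{j+1}=A_j^{1+4\alpha},\qquad J_j=e^{-(\log A_j)^2},\qquad\tau_j=1/\log A_j,\qquad e_j=(f-A_jW)_+.
\]
Let $j_0$ be a large integer. Put $t_j=0$ for $j<j_0$, $t_{j_0}=1$, and $t_{j+1}=t_j+5\tau_j$ for $j\ge j_0$. Then all $t_j<2$. Our aim is to prove, for every $j$,
\[
\int_{t_j}^7\!\int_{\T}\nu[e_j]\dd x\dd t\le J_j.\tag{${\rm I}_j$}
\]
In Lemmas \ref{back}--\ref{ext} we fix $j\ge j_0$ and assume $({\rm I}_0),\dots,({\rm I}_j)$. We write $A,J,\tau$ for $A_j,J_j,\tau_j$, and set
\[
G_k=A^{1+k\alpha}W\le A^2W,\qquad h_k=(f-G_k)_+,\qquad g_k=f-h_k,\qquad k=0,1,2,3.
\]
All statements are for $j_0$ large. In particular $A^\alpha\ge2$, so that
\begin{equation}\label{two}
G_k\le f\le2h_{k-1}\quad\text{on }\{h_k>0\},\qquad k\ge1.
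\end{equation}

A number is called \emph{negligible} if it is at most $J^{1+\delta}$ with some $\delta>0$ depending only on $\gm$, and not on $\alpha$. A function $a(t,x,v)\ge0$ is negligible if $\iint\nu[a]\dd x\dd t$ is. Fixed powers of $A$ and of $\log(1/J)$ are $J^{-o(1)}$ and do not affect this notion. We put $\eta=J^{\delta_0}$, and write $X\lap Y$ if $X\le\eta^{-N}Y$ with an absolute constant $N$. Only finitely many such $N$ occur, and we take $\delta_0=\delta_0(\gm)>0$ so small that $N\delta_0<(1/2-\gm)/12$ for all of them.

Let $\nu_0=\nu[h_0]\one_{\{t_j\le t\le7\}}$ and
\[
P(t,x)=\int_0^1\!\!\int_{|v|\le1}\nu_0(t-s,x-sv)\dd v\dd s.
\]
This measures how strongly the excess shields $(t,x)$ from slow particles.

\begin{lemma}\label{back}
There are $c_0,C_0>0$, independent of $j,j_0$, such that $\Lambda_1\ge\mu(v):=c_0\vv^\gm$ whenever $t\ge t_j+\tau$, $P(t,x)\le1$, $C_0\le|v|\le n$, and
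\[
aW(v)\le c_0,\qquad\int_{|w|\ge|v|/3}f^a\dd w\le|v|\qquad\text{for some }a\ge0.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{loss} it suffices to show that $Z\le C+P$. We use
\[
\nu[f]\le CA_0+\sum_{l<i}\min\{\nu[e_l],CA_{l+1}\}+\nu[e_i]
\]
at times in $[t_i,t_{i+1})$ for $j_0-1\le i<j$, and with $i=j$ at times after $t_j$. The $l$-th term has norm at most $CA_{l+1}J_l^{1/5}$ in $L^5([t_l,7]\times\T)$. For $i<j$ the last term enters $Z$ only with $s\ge\tau_{i+1}$. Thus \eqref{d1} and \eqref{d2} give
\[
Z\le CA_0+C\sum_{l\ge0}\big(A_{l+1}J_l^{1/5}+\tau_{l+1}^{-3}J_l\big)+P\le C+P.\qedhere
\]
\end{proof}

The next lemma shows that collisions below one barrier almost never reach the next one.

\begin{lemma}\label{gg}
For $t\ge t_j+2\tau$ and outside a set of $(t,x)$ of negligible measure,
\[
Q^+(g_{k-1},g_{k-1})\le CA^{-\alpha/2}\vv^\gm G_k,\qquad k=2,3.
\]
\end{lemma}

\begin{proof}
Let $u=(f-A^{\alpha/2}W)_+$. We claim that outside such a set
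\begin{equation}\label{dilute}
\int_{|v|\le A^6}u\dd v\le1/A.
\end{equation}
Granting this, $b=\min\{u,A^2W\}$ satisfies $\rho[b]\le C/A$. Splitting at $|v-w|=\vv/2$ gives
\[
\vv\int\frac{b(w)}{|v-w|}\dd w\le C\rho[b]+C\vv(A^2W(v))^{1/3}\rho[b]^{2/3}\le C.
\]
Since $g_{k-1}\le A^{\alpha/2}W+b$, the result follows from Lemma \ref{gain}(3).

To prove \eqref{dilute}, let $i$ be the largest index with $A_i\le A^{\alpha/8}$. Then $A_i\ge A^{\alpha/16}$, so $J_i$ is smaller than any fixed power of $1/A$. The function $\phi=\min\{1,P+\nu[e_i]\}^{1/3}$ satisfies $\int_{t_j}^7\int\phi^5\le CJ_i$. For $t\ge t_j+\tau$, Lemma \ref{back} with $a=A_i$ gives $\Lambda(f)\ge\mu$ on $\{u>0,\ \phi<1\}$. By \eqref{split} with $a=A_i$, $b=A$, Lemma \ref{gain}, and $\nu[e_i]\le CA+\nu_0$,
\begin{align*}
(1-f)\Gamma(f)&\le C\nu_0+CA_i^2\vv^\gm W+CA\nu[e_i]^{(1+\gm)/3}\\
&\le C\nu_0+\mu A^{\alpha/2}W+CA^2\phi.
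\end{align*}
Hence $(\cT+\mu)u\le C\nu_0+CA^3\phi$ for $|v|\le A^6$ and $t\ge t_j+\tau$. Moreover $\mu\ge cA^{\alpha\gm/7}$ at all velocities where $u$ can be positive.

Integrate along characteristics from time $t_j+\tau$, and then over $|v|\le A^6$. The initial value contributes at most $CA^{18}\exp(-c\tau A^{\alpha\gm/7})$. By \eqref{d2}, the term $\phi$ contributes at most $CA^{21}J_i^{1/5}$. By \eqref{d1}, the part of $\nu_0$ with flight time at least $J^{1/4}$ contributes at most $CJ^{1/4}$. These add up to less than $1/(2A)$. The remaining part has norm at most $CA^{18}J^{5/4}$ in $L^1_{t,x}$, so it exceeds $1/(2A)$ only on a set of negligible measure.
\end{proof}

Next we derive an entropy inequality for the excess. Put
\[
\varpi=J\vv^{-6}\one_{\{|v|\le n\}},\qquad\hh=\varpi+(1-2\varpi)h_1,
\]
so that $h_1\le2\hh$ and $\int_{t_j}^7\int\nu[\hh]\le CJ$.

\begin{lemma}\label{ent}
There is $s_1\in[t_j+2\tau,t_j+3\tau]$ such that $\Sigma:=\cT\hh-Q(\hh)$ satisfies
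\[
\sup_{s_1\le t\le7}\|\hh(t)\|_{L^1}+\int_{s_1}^7\big(\|\Sigma\|_{L^1}+D(\hh)\big)\dd t\le A^3J.
\]
\end{lemma}

\begin{proof}
Write $h=h_1$, $g=g_1$ and $\Sigma_0=\cT h-Q(h)$. By $({\rm I}_j)$ we can choose $s_1$ with $\|h(s_1)\|_{L^1}\le J/\tau$. On $\{h=0\}$ we have $\cT h=0$ and $Q(h)\ge0$, so $\Sigma_0\le0$. On $\{h>0\}$,
\[
\Sigma_0=Q(f)-Q(h)\le CQ^+(g,g)+CQ^+(g,h)+\int Bhh_*(g'+g_*')\dd\sg\dd v_*.
\]
There $Q^+(g,g)\le CA^2\vv^\gm G_1\le CA^2\vv^\gm h_0$ by \eqref{two}. The $v$-integral of the last term is at most $C\int gQ^+(h,h)\dd v$. So Lemma \ref{gain}(1) gives $\int(\Sigma_0)_+\dd v\le CA^2\nu_0$. Since $\int Q(h)\dd v=0$, the mass balance of $h$ controls the negative part too:
\[
\sup_{t\ge s_1}\|h(t)\|_{L^1}+\int_{s_1}^7\|\Sigma_0\|_{L^1}\dd t\le CA^2J.
\]

We also need a crude weighted bound. Fix $0<\kappa<1/2-\gm$. From $0\le g\le A^2W$ and $\cT g\ge-CA^2W\vv^\gm\nu[f]$ we get, in the same way, $\int\|\cT g\|_{L^1_\kappa}\dd t\le CA^2$. Since $\Sigma_0=Q(f)-Q(h)-\cT g$, Lemma \ref{gain}(4) yields $\int\|\Sigma_0\|_{L^1_\kappa}\dd t\le CA^2$. Finally
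\[
\Sigma=(1-2\varpi)\Sigma_0+\big[Q(h)-Q(\hh)-2\varpi Q(h)\big],
\]
and the bracket is $O(J)$ in $L^1_\kappa$.

On $|v|\le n$ we have $|\log(\hh/(1-\hh))|\le\log(1/\varpi)\le C\log(1/J)+CJ\vv^\kappa$. Multiplying the equation of $\hh$ by this logarithm gives
\[
\int_{s_1}^7D(\hh)\dd t\le S(\hh(7))+\int_{s_1}^7\!\iint|\Sigma|\log(1/\varpi)\le CA^2J\log(1/J).
\]
Here we used $S(\hh)\le\iint\hh(1+\log(1/\varpi))$.
\end{proof}

Since $\frac23(2-\gm)>1$, the energy bound shows that $h_1\one_{\{|v|\ge J^{-2/3}\}}$ is negligible. The rest of $h_1$ lives on the $O(\log(1/J))$ shells
\[
V_U=\{U\le|v|<2U\},\qquad U=1,2,4,\dots,\quad U\le J^{-2/3}.
\]
For each of them put
\begin{equation}\label{zeta}
\ell=\eta/U,\qquad m_U=\min\{J,U^{-2}\},\qquad\zeta=U^{1+2\gm}m_U\le J^{1/2-\gm}.
\end{equation}
At times $t\ge s_1$, the mass of $\hh$ in $\{|v|\ge U/3\}$ is at most $CA^3m_U$. The next lemma says that the excess is essentially in free flight.

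\begin{lemma}\label{free}
For each $U$ there is a partition of $[s_1,7]$ into intervals $I$ of length at most $\ell$, and there are functions $0\le\varphi_I\le\one_{V_U}$ with $\cT\varphi_I=0$, such that the masses $m_I=\|\varphi_I(t)\|_{L^1}$ satisfy
\begin{equation}\label{mI}
m_I\le A^4m_U,\qquad U^\gm\ell\sum_Im_I\le A^4J,
\end{equation}
and $\sum_I(h_1\one_{V_U}-\varphi_I)_+\one_I(t)$ is negligible, uniformly in $U$.
\end{lemma}

\begin{proof}
Cut $[s_1,7]$ by a grid of step $\ell$. Let $\hh^-,\hh^+$ be the solutions of the free transport equation that agree with $\hh$ at the left and right end of $I$. Put $\varphi_I=\min\{1,4\hh^-+4\hh^+\}\one_{V_U}$. Averaging over translations of the grid, we find one for which \eqref{mI} holds.

Let $d=\int B\big(\sqrt{\Pi^+(\hh)}-\sqrt{\Pi^-(\hh)}\big)^2\dd\sg\dd v_*$ and $\tilde\nu=\nu[\hh]$. By the Cauchy-Schwarz inequality and Lemma \ref{gain}(1), on $V_U$,
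\[
-2\big(C_1U^\gm\tilde\nu\hh d\big)^{1/2}\le Q(\hh)\le2\big(C_1\tilde\nu d\big)^{1/2}.
\]
Let $a(r)=U^{1-\gm}(\ell/r)^{3/4}$. For $t\in I$ define
\[
X_\pm=\int a(r)\,d(t\pm r,x\pm rv,v)\dd r,\qquad Y_\pm=C_1\int\frac{\tilde\nu(t\pm r,x\pm rv)}{a(r)}\dd r,
\]
integrating over $r>0$ with $t\pm r\in I$. Let $X_0$ be the integral of $|\Sigma|$ along the same characteristic over $I$, and let $y=\hh(t,x,v)$. Integrating $\hh$ backward and $\min\{\hh,y\}$ forward gives
\[
y\le\hh^-+X_0+2\sqrt{X_-Y_-},\qquad y\le\hh^++X_0+2\sqrt{yX_+U^\gm Y_+}.
\]
Use the second inequality if $U^\gm Y_+\le1$, and the first otherwise. In both cases
\[
\hh\le2\hh^-+2\hh^++2X_0+4X_-+4X_++U^\gm Y_-Y_+.
\]
We integrate the last four terms over $[s_1,7]\times\T\times V_U$ with the weight $U^\gm$. Since $U^\gm\ell\le\eta$ and $U^\gm\int_0^\ell a=4\eta$, the terms $X_0,X_\pm$ contribute at most $C\eta A^3J$.

For the last term, let $b(t)=\|\tilde\nu(t)\|_{L^1}\one_{[s_1,7]}(t)$. Then $\int b\le CJ$, and $\sup b\lap J^{1-\gm/2}$ by interpolation between mass and energy. As $\ell U\le1$, \eqref{d1} gives
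\begin{align*}
\iiint Y_-Y_+&\le C\int\!\!\int_0^\ell\!\!\int_0^\ell\frac{b(t-r)b(t+r')}{a(r)a(r')(r+r')^3}\dd r\dd r'\dd t\\
&\le CU^{2\gm-2}\ell^{-1}\sup b\int b.
\end{align*}
So this term contributes $\lap U^{4\gm-1}J^{2-\gm/2}\le UJ^{7/4}\le J^{13/12}$.
\end{proof}

We turn to the particles scattered out of the excess. Let $Ka=Q^+(a,W)$. Define $K^\flat$ by keeping in \eqref{carl} only the collisions with
\[
|w_*|\le1/\eta,\qquad|v|\ge\eta\la w\ra,\qquad|v-w|\ge\eta\la w\ra.
\]
For given incoming velocities with difference $z$, the rate at which the outgoing velocity falls in a ball of radius $r$ is at most $C|z|^\gm\min\{1,r^2/|z|^2\}\le Cr^\gm$. Hence, for $a\ge0$,
\begin{equation}\label{K1}
\rho[Ka]\le C\nu[a],\qquad\rho[(K-K^\flat)a]\le C(\eta^\gm+\eta^{1/2-\gm})\nu[a].
\end{equation}
The kernel $k^\flat(v,w)$ of $K^\flat$ satisfies $k^\flat\lap\la w\ra^{\gm-2}$. Since $(v-w_*)\cdot(v-w)=0$, it vanishes unless
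\begin{equation}\label{K2}
\eta\la w\ra\le|v|,|v-w|\le2\la w\ra/\eta,\qquad|v\cdot(v-w)|\le|v-w|/\eta.
\end{equation}

\begin{lemma}\label{debris}
On $[s_1,7]$ we can write $h_1=h^\flat+h^\sharp$ with $h^\flat,h^\sharp\ge0$, so that:
\begin{enumerate}
\item[(1)] $h^\sharp$ is negligible;
\item[(2)] where $h^\flat>0$, we have $P\le1$ and $\int_{|w|\ge|v|/3}h_1\dd w\le|v|$;
\item[(3)] the solution of $\cT\psi^\flat=K^\flat h^\flat$, $\psi^\flat(s_1)=0$, satisfies $\nu[\psi^\flat]\le J^{(1/2-\gm)/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work on one shell $V_U$ and sum over $U$ at the end.

{\bf Step 1. Definition of $h^\flat$.} Let $\beta(t)=\|\nu_0(t)\|_{L^1}$ and $\bar\beta=U^\gm m_U/\eta$. Call $I$ good if $\int_{I'}\beta\le\bar\beta|I'|$ for every interval $I'\supset I$. Write $P=P_1+P_2$, where $P_1$ is the part with $s\le\ell$. Let $\rho_I^*(t,\cdot)$ be the Hardy-Littlewood maximal function of the periodic function $\rho[\varphi_I](t,\cdot)$. Let $\Omega$ be the set of $(t,x)$ such that $t$ lies in a good $I$ and
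\[
P_1>1/2,\qquad\text{or}\qquad\int_{|w|\ge U/3}h_1\dd w>U,\qquad\text{or}\qquad\rho_I^*>U.
\]
Put $h^\flat=\min\{h_1,\varphi_I\}$ if $t$ lies in a good $I$, $(t,x)\notin\Omega$ and $P_2\le1/2$. Otherwise put $h^\flat=0$. Then (2) holds.

{\bf Step 2. Proof of (1).} By Lemma \ref{free} it suffices to bound the integral of $U^\gm\sum_I\varphi_I\one_I$ over the three excluded sets.

By the maximal inequality, the bad intervals have total length at most $CJ/\bar\beta$. By \eqref{mI} they contribute at most $C\eta A^4J$.

Next let $I$ be good and let $x(t)$ be a straight line with velocity in $V_U$. During $I$ it spends time at most $Cs/U$ within distance $2s$ of any given point of $\T$. Also
\[
P_2(t,x)\le C\int_\ell^1s^{-3}\int_{{\rm dist}(y,x)\le s}\nu_0(t-s,y)\dd y\dd s.
\]
Summing over $s=\ell,2\ell,4\ell,\dots$ we obtain
\[
\int_IP_2(t,x(t))\dd t\le C\sum_ss^{-3}\cdot\frac sU\cdot\bar\beta s\le\frac{C\bar\beta}{U\ell}\lap\zeta\ell.
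\]
By \eqref{mI}, the set $\{P_2>1/2\}$ contributes $\lap\zeta J$.

Finally consider $\Omega$. We have $\|P_1(t)\|_{L^1}\le C\int_{t-\ell}^t\beta$. So Chebyshev's inequality, the maximal inequality and \eqref{mI} show that
\[
\omega:=\sup_t|\{x:(t,x)\in\Omega\}|\lap U^{\gm-1}m_U,\qquad|\Omega|\lap J/U.
\]
Lines that spend time less than $\eta\ell$ in $\Omega$ during $I$ contribute at most $\eta A^4J$. Any other line through a point $(t,x)$, $t\in I$, spends time at least $\eta\ell/2$ in $\Omega$ at times $t+r$ with $\eta\ell/4\le|r|\le\ell$. By \eqref{d1}, the velocities in $V_U$ with this property form a set of measure at most $C\omega(\eta\ell)^{-3}$. Since $\varphi_I\le1$, these lines contribute $\lap U^{\gm+3}\omega|\Omega|\lap\zeta J$. By \eqref{zeta}, (1) follows.

{\bf Step 3. Proof of (3).} The contribution of our shell to $\rho[\psi^\flat](t,y)$ is
\[
\int_0^{t-s_1}\!\iint k^\flat(v,w)\,(h^\flat\one_{V_U})(t-r,y-rv,w)\dd w\dd v\dd r,
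\]
and it is carried by speeds $|v|\lap U$. By \eqref{d1}, the part with $r\ge\ell$ is $\lap U^{\gm-2}U^3m_U$.

The part with $r\le\ell$ involves at most two intervals $I$. Fix one, and substitute $\xi=r(v-w)$ for $v$. Since $\cT\varphi_I=0$,
\[
h^\flat(t-r,y-\xi-rw,w)\le\varphi_I(t,y-\xi,w),
\]
and the right side does not depend on $r$. With $p=|\xi|/r$ we have $r^{-3}|{\rm d}r|=|\xi|^{-2}p\,|{\rm d}p|$. By \eqref{K2}, $\eta U\le p\le6U/\eta$ and $|p+w\cdot\xi/|\xi||\le1/\eta$. Therefore $|\xi|\le6$ and
\[
\int_0^\ell k^\flat(w+\xi/r,w)\,r^{-3}\dd r\lap U^{\gm-1}|\xi|^{-2}.
\]
Suppose that the integrand is nonzero at some $(r_0,\xi_0,w_0)$ with $R\le|\xi_0|\le2R$. Then $r_0\le2R/(\eta U)$, and $\rho_I^*\le U$ at the point $(t-r_0,y-\xi_0-r_0w_0)$. At time $t-r_0$, all lines with $|\xi|\le2R$ and $w\in V_U$ are within distance $12R/\eta$ of this point. Hence
\[
\int_{|\xi|\le2R}\rho[\varphi_I](t,y-\xi)\dd\xi\lap\min\{UR^3,m_U\}.
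\]
Summing over dyadic $R$, the part with $r\le\ell$ is $\lap U^{\gm-1}U^{2/3}m_U^{1/3}$. So the contribution of the shell to $\nu[\psi^\flat]$ is
\[
\lap U^{1+2\gm}m_U+U^{2\gm-1/3}m_U^{1/3}\le\zeta+\zeta^{1/3}.\qedhere
\]
\end{proof}

Let $\cG_sq$ denote the solution of $(\cT+\mu)u=q$ with $u(s)=0$. For $q\ge0$,
\begin{equation}\label{G1}
\int_s^7\!\int\nu[\cG_sq]\dd x\dd t\le C\int_s^7\|q\|_{L^1}\dd t.
\end{equation}
We now show that collisions within the excess leave only a negligible remainder.

\begin{lemma}\label{ext}
Let $k\in\{2,3\}$ and $s_1\le s\le2$. Then $h_k\le A^3\cG_sKh_{k-1}+H$ on $[s+\tau,7]$, where $H$ is negligible on this interval.
\end{lemma}

\begin{proof}
Let $\chi$ be the indicator of $\{\Lambda_1<\mu\}$, and let $\bar\Lambda=\Lambda(f)+\mu\chi$. Let $\Lambda_h$ be the part of $\Lambda(f)$ obtained by replacing the factor $f_*$ by $(h_k)_*$. Since $h_k=0$ for $|v|\le1$, we have $\bar\Lambda\ge\mu+\Lambda_h$. Define
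\[
(\cT+\bar\Lambda)\psi=A^3Kh_{k-1},\quad\psi(s)=0,\qquad H=(f-G_k-\psi)_+.
\]
Then $H\le h_k\le H+\psi$ and $\psi\le A^3\cG_sKh_{k-1}$. Apply \eqref{split} with $aW=G_{k-1}$ and $bW=G_k$. It gives
\begin{gather*}
(\cT+\mu+\Lambda_h)H\le\Gamma_b+q,\\
q=\mu\chi f\one_{\{h_2>0\}}+\big(CQ^+(g_{k-1},g_{k-1})-\mu G_k\big)_+.
\end{gather*}
On $\{h_2>0\}$ we have $G_1\le A^{-\alpha}$. So Lemma \ref{back}, with $aW=G_1$, and Lemma \ref{debris}(2) show that $\chi h^\flat=0$ there. By \eqref{two}, the first term of $q$ is at most $2\mu h^\sharp$. By Lemma \ref{gg}, the second term vanishes outside a set of $(t,x)$ of negligible measure, and its $v$-integral is at most $CA^4$. Thus $\iiint q$ is negligible.

By the symmetry of collisions, $\int\Gamma_b\dd v=\int h_k\Lambda_h\dd v\le\int(H+\psi)\Lambda_h\dd v$. The terms $H\Lambda_h$ cancel, and we get
\begin{equation}\label{Hmass}
\frac{\rm d}{{\rm d}t}\|H\|_{L^1}+\|\mu H\|_{L^1}\le\iint(\psi\Lambda_h+q)\dd v\dd x.
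\end{equation}
Since $h_{k-1}\le h_1$, we have $\psi\le A^3(\psi^\flat+\psi^\sharp)$, where
\[
(\cT+\bar\Lambda)\psi^\sharp=Kh_1-K^\flat h^\flat,\qquad\psi^\sharp(s)=0.
\]
The integral of $\psi^\sharp\Lambda_h$ is at most that of this source, which is negligible by \eqref{K1} and Lemma \ref{debris}(1). Also $\int\psi^\flat\Lambda_h\dd v\le C\nu[\psi^\flat]\nu_0$, whose integral is negligible by Lemma \ref{debris}(3). So the right side of \eqref{Hmass} has negligible time integral.

Finally $\|H(s)\|_{L^1}\le2A^3J$, $\mu\ge cA^{2\gm/7}$ on the support of $H$, and $\exp(-c\tau A^{2\gm/7})\le J$. Hence \eqref{Hmass} shows first that $\|H(s+\tau)\|_{L^1}$ is negligible, and then that $\int_{s+\tau}^7\|\mu H\|_{L^1}\dd t$ is.
\end{proof}

\begin{proposition}\label{tail}
If $\alpha$, $j_0$ and $\vep$ are suitably chosen, $({\rm I}_j)$ holds for all $j$. Consequently $\|\nu[f]\|_{L^p([2,7]\times\T)}\le C_p$ for every $p<\infty$.
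\end{proposition}

\begin{proof}
We first prove the induction step. Let $s_2=s_1+\tau$. Let $\cG^\flat$ be the part of the Duhamel integral $\cG_{s_1}$ with flight time $r\ge\eta\vv^{-\gm}$. The remaining part satisfies \eqref{G1} with constant $\eta$. By Lemma \ref{ext} with $(k,s)=(2,s_1)$ and \eqref{K1},
\[
h_2\le A^3\cG^\flat K^\flat h_1+\text{(negligible)}\qquad\text{on }[s_2,7].
\]
Apply the lemma again with $(k,s)=(3,s_2)$. Since $s_2+\tau\le t_{j+1}$,
\begin{equation}\label{h3}
h_3\le A^6\cG_{s_2}K^\flat\cG^\flat K^\flat h_1+\text{(negligible)}\qquad\text{on }[t_{j+1},7].
\end{equation}

Fix $v$ with $V=|v|\ge2$, and put $m_V=\min\{J,V^{-2}\}$. By \eqref{K2}, both earlier velocities in \eqref{h3} have weights $\la\cdot\ra$ comparable to $V$, up to powers of $\eta$. So if $k^\flat(v,w)\ne0$, then $K^\flat h_1(t,x,w)\lap V^{\gm-2}\phi(t,x)$, where $\phi$ is independent of $w$ and $\|\phi(t)\|_{L^1}\lap m_V$. Moreover these $w$ lie in a slab
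\[
O=\{w:\ |w|\lap V,\ |v\cdot w-V^2|\lap V\}
\]
of thickness $\lap1$. For $r\le7$, the set $x-rO$ meets $\lap(1+rV)^2$ unit cubes. Therefore
\[
\int_O\phi(t-r,x-rw)\dd w\lap r^{-3}(1+rV)^2m_V.
\]
We integrate over the flight times allowed in $\cG^\flat$, for which $V^{-\gm}\lap r\le7$. This gives $K^\flat\cG^\flat K^\flat h_1\lap V^{2\gm-2}m_V\log V$. So the first term in \eqref{h3} is
\[
\lap V^{\gm-2}m_V\log V\le CV^{3/2+\gm}(\log V)\,m_V\,W(v)\le CJ^{(1/2-\gm)/3}W(v),
\]
and hence is at most $W(v)$. Since $h_3=0$ for $|v|<2$ and $e_{j+1}\le(h_3-W)_+$, we conclude that
\[
\int_{t_{j+1}}^7\!\int\nu[e_{j+1}]\dd x\dd t\le J^{1+\delta},\qquad\delta=\delta(\gm)>0.
\]

Now choose $\alpha$ with $(1+4\alpha)^2\le1+\delta$, so that $J^{1+\delta}\le J_{j+1}$. Then fix $j_0$ large enough for all the above. By \eqref{hyp} and interpolation, the integrals in $({\rm I}_j)$ are at most $C\vep^{1-\gm/2}$. So $({\rm I}_0),\dots,({\rm I}_{j_0})$ hold for small $\vep$, and the induction is complete.

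Finally, $\nu[f]\le CA_j+\nu[e_j]$. So the subset of $[2,7]\times\T$ where $\nu[f]>CA_j+1$ has measure at most $J_j$. This gives the $L^p$ bounds.
\end{proof}

\section{Moment Estimates}

\noindent{\bf Proof of Theorem \ref{reg}.} Put $M_k(t,x)=\int f\vv^k\dd v$. By Proposition \ref{tail} and \eqref{d2}, $Z\le C$ for $t\ge3$. So Lemma \ref{loss} with $a=0$ gives
\begin{equation}\label{low}
\Lambda_1(v)\ge|v|^\gm\Big(c-C|v|^{-2}\int_{|w|\ge|v|/3}f\dd w\Big),\qquad t\ge3,\quad100\le|v|\le n.
\end{equation}

{\bf Step 1.} We create global moments by the usual Povzner argument (cf.\ \cite{Des}). Let $k\ge20$ and $\Delta=\la v'\ra^k+\la v_*'\ra^k-\vv^k-\la v_*\ra^k$. Then
\[
\int Q(f)\vv^k\dd v=\int_{|v_*|\le|v|}B_n\Pi^-(f)\Delta\dd\sg\dd v_*\dd v.
\]
In this region $\Delta\le C_k\vv^{k-2}\la v_*\ra^2$, so $B_n\Delta\le C_k\vv^k\la v_*\ra^\gm$. For the collisions in \eqref{special}, $\Delta\le-\frac12\vv^k$. By \eqref{low}, these dominate when $|v|\ge C_k(1+\nu[f])^{1/\gm}$. For smaller $|v|$ we use $f\le1$. Thus
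\[
\int Q(f)\vv^k\dd v\le-cM_{k+\gm}+C_k(1+\nu[f])^{p_k}
\]
for some $p_k<\infty$. By H\"older's inequality and Proposition \ref{tail}, $y(t)=\|f(t)\|_{L^1_k}$ satisfies $y'+cy^{1+\gm/k}\le\phi$ on $[3,7]$, where $\phi\ge0$ and $\int\phi\le C_k$. The function $z=y-\int_3^t\phi$ satisfies $z'\le-cz^{1+\gm/k}$ while it is positive. Hence $y\le C_k$ on $[4,7]$.

Since $f\le1$, we have $M_k^5\le C_kM_{5k+12}$. So every $M_k$ is bounded in $L^5([4,7]\times\T)$.

{\bf Step 2.} Fix $|v|\ge100$ and let $a=f\one_{\{|\cdot|\ge|v|/3\}}$. At least one of $|v'|,|v_*'|$ exceeds $|v|/3$. So Lemma \ref{gain}(1),(2) give
\[
\Gamma(f)(v)\le C\nu[a]+C|v|^2\nu[a]^{(1+\gm)/3}.
\]
Also $\nu[a]\le C_{k'}|v|^{\gm-k'}M_{k'}$. Together with \eqref{low}, this shows that for each $k$ there is $k'$ with
\[
(\cT+c\vv^\gm)f\le C_k\vv^{-k}(1+M_{k'}),\qquad t\ge3.
\]
For $|v|\le100$ this follows from $\Gamma(f)\le C\nu[f]$. Hence, for $s\ge4$ and $t\ge s+1$,
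\[
f(t,x,v)\le e^{-c\vv^\gm}+C_k\vv^{-k}\int_0^{t-s}(1+M_{k'})(t-r,x-rv)\dd r.
\]
Take $s=4$, integrate over dyadic shells in $v$, and use \eqref{d2}. This shows that all $M_k$ are bounded on $[5,7]\times\T$. Taking $s=5$ then proves the theorem. \hfill$\Box$

\section{Existence of Solutions}

For finite $n$, the collision operator is Lipschitz in $L^\infty$ on functions with values in $[0,1]$. The contraction argument of \cite{Do} gives a unique global $n$-solution for each datum. For all $n\le\infty$, $n$-solutions conserve mass, momentum and energy, and satisfy
\begin{equation}\label{H}
\int_s^tD(f)\le S(f(t))-S(f(s)),\qquad0\le S(f)\le C(1+\|f\|_{L^1_2}).
\end{equation}
To see the first inequality, put $\varpi=\delta\vv^{-6}\one_{\{|v|\le n\}}$. As in Lemma \ref{ent}, $\varpi+(1-2\varpi)f$ solves the equation up to a source that is $O(\delta)$ in $L^1_\kappa$. Write its entropy balance, let $\delta\to0$, and use Fatou's lemma.

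The next two lemmas are essentially due to Lions \cite{Lions}; see also \cite{LL}. We include short proofs.

\begin{lemma}\label{cubic}
Let $a_l,b_l,c_l$ converge weak-$*$ in $L^\infty(\R^3)$ to $a,b,c$. Let $v_1,v_2,v_3$ be three different members of $v,v_*,v',v_*'$. Then $a_l(v_1)b_l(v_2)c_l(v_3)$ converges to $a(v_1)b(v_2)c(v_3)$ weak-$*$ in $L^\infty({\rm d}v\dd v_*\dd\sg)$. In particular $\Pi(a_l)\rightharpoonup\Pi(a)$.
\end{lemma}

\begin{proof}
By symmetry we may take $(v_1,v_2,v_3)=(v',v_*',v)$. These three velocities determine the collision, so products of $C_c$ functions of $v',v_*',v$ span a dense subspace of $L^1$. We absorb such factors into $a_l,b_l,c_l$. The function $\int a_l(v')b_l(v_*')\dd\sg\dd v_*$ then converges weakly, because $a_l\otimes b_l$ does. It has uniformly bounded support. It is bounded in $H^1$, because the gain operator with constant kernel maps $L^2$ functions supported in a fixed ball boundedly into $H^1$ \cite{BD}. So it converges strongly in $L^2$, which proves the first claim. The second follows since the quartic terms in $\Pi$ cancel.
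\end{proof}

\begin{lemma}\label{comp}
Let $f_l$ be $n_l$-solutions on $[0,\infty)$, bounded in $L^1_2$, where $n_l\le\infty$ and $n_l\to\infty$. Along a subsequence, $f_l$ converges weak-$*$ to a weak solution $f$ of Eq.(BFD). Moreover $f_l(t)\rightharpoonup f(t)$ for every $t$, and $f_l(t,x,\cdot)\rightharpoonup f(t,x,\cdot)$ for a.e.\ $(t,x)$.
\end{lemma}

\begin{proof}
We have $|\cT f_l|\le C\vv^\gm\nu[f_l]$, and $\nu[f_l]$ is bounded in $L^\infty_tL^{5/4}_x$ because $f_l\le1$. This gives weak equicontinuity in $t$. By the averaging lemma \cite{DLM}, bounds on $f_l$ and $\cT f_l$ in $L^{5/4}_{\rm loc}$ make $\int f_l\phi(v)\dd v$ relatively compact in $L^1_{\rm loc}$ for each $\phi\in C_c^\infty$. A diagonal argument gives the stated convergences.

For $|v|\le R$ and $L\ge4R$, the collisions with $|v-v_*|\ge L$ contribute to $|Q(f_l)|$ at most
\[
C\int_{|w-v|\ge L/\sqrt2}f_l(w)|w-v|^\gm\dd w.
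\]
For the gain term this follows from \eqref{carl}, on bounding by $1$ the factor whose velocity is nearer to $v$. This integral is $O(L^{\gm-2})$ in $L^1(\T)$. In the remaining collisions we pass to the limit by Lemma \ref{cubic} and dominated convergence.
\end{proof}

Lemma \ref{comp} proves the existence statement in Theorem \ref{main}.

\section{Convergence to Equilibrium}

\begin{lemma}\label{limit}
In Lemma \ref{comp} suppose that $\int_0^LD(f_l)\dd t\to0$ for every $L$. Then the limit is a function $F_*(v)$ which is zero or an equilibrium. If also $\inf_lS(f_l(0))>0$, then $F_*$ has the form \eqref{FD}, and along a subsequence $\int_0^L\|f_l-F_*\|_{L^1}\dd t\to0$ for every $L$.
\end{lemma}

\begin{proof}
Since $|\Pi|\le2|\sqrt{\Pi^+}-\sqrt{\Pi^-}|$, we may assume that $\Pi(f_l)\to0$ locally in measure for a.e.\ $(t,x)$. By Lemma \ref{cubic}, $\Pi(f)=0$. So $\cT f=0$, and $f(t,x,\cdot)$ is zero or an equilibrium for a.e.\ $(t,x)$.

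The superlevel sets of equilibria are balls, so equilibria form a bounded set in $BV_{\rm loc}(\R^3)$. Thus the Fourier coefficients in $x$,
\[
\hat f(t,m,v)=e^{-2\pi{\rm i}t\,m\cdot v}\hat f(0,m,v),
\]
stay in a compact subset of $L^1_{\rm loc}$. For $m\ne0$ they tend weakly to zero as $t\to\infty$, while their modulus is constant in $t$. Hence they vanish, and $f=F_*(v)$.

The entropy is concave, and hence weakly upper semicontinuous on bounded subsets of $L^1_2$. So the second assumption gives $S(F_*)>0$, and $F_*$ has the form \eqref{FD}.

For strong convergence we use the argument of Liu and Lu \cite{LL}. Fix a typical $(t,x)$, and let $u=f_l-F_*\rightharpoonup0$. Let $\chi$ be the indicator of $\{|v|^2+|v_*|^2\le R^2\}$. We know that $-\int\chi\,u\,\Pi(F_*+u)\dd\sg\dd v_*\dd v\to0$. Expand the integrand in $u,u_*,u',u_*'$. By Lemma \ref{cubic}, all terms tend to zero except possibly two. One is the integral of $u^2$ against a fixed weight that is positive on $|v|<R$. The other is
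\[
\int\chi\,uu_*u'u_*'=8\int_{\R^3}\!\int_0^\infty\!\chi\,r^2\Big(\int_{{\mathbb S}^2}u(y+r\sg)u(y-r\sg)\dd\sg\Big)^2\dd r\dd y\ge0,
\]
where $y=(v+v_*)/2$ and $r=|v-v_*|/2$. Hence $u\to0$ in $L^2_{\rm loc}(\R^3)$. Dominated convergence and the energy bound finish the proof.
\end{proof}

\begin{lemma}\label{contr}
Let $F$ have the form \eqref{FD}. Let $\Phi$ be a radial, nonincreasing, rapidly decreasing function with $F\le\Phi\le1$. There are $k,L$ with the following property. Let $f\le\Phi$ solve Eq.(BFD) on $[s,\infty)$, with the mass, momentum and energy of $F$. Suppose that $\int_t^{t+1}\|f-F\|_{L^1}\le1/L$ for all $t\ge s$. Then
\[
N(s+L)\le\tfrac12N(s),\qquad\text{where }\ N(s)=\sup_{t\ge s,\,x,\,v}\vv^k|f-F|.
\]
\end{lemma}

\begin{proof}
{\bf Step 1.} In $\Pi$ we replace $F$ by $f$ one velocity at a time, starting with $v$. Then $u=f-F$ solves
\begin{equation}\label{lin}
(\cT+\cN)u=\cL_fu:=\int B\,(p_1u_*+p_2u'+p_3u_*')\dd\sg\dd v_*,
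\end{equation}
with $\cN=\Gamma(F)+\Lambda(F)\ge c\vv^\gm$. The $p_i$ are polynomials in the values of $f$ and $F$, and
\begin{equation}\label{pi}
|p_1|\le\Phi+\Phi'\Phi_*',\qquad|p_2|\le\Phi_*'+\Phi\Phi_*,\qquad|p_3|\le\Phi'+\Phi\Phi_*.
\end{equation}
Let $\tilde\Phi(v)=\Phi(v/\sqrt2)$. By conservation of energy, for any function $u$,
\[
|\cL_fu|\le C\tilde\Phi\vv^\gm\nu[|u|]+CQ^+(\tilde\Phi,|u|).
\]
The plane $E_{v,w}$ is at a distance $p\ge|v|-2|w|$ from the origin, and the integral of $\la\cdot\ra^{-k}$ over it is $2\pi\la p\ra^{2-k}/(k-2)$. So \eqref{carl} gives
\[
\limsup_{|v|\to\infty}\vv^{k-\gm}Q^+(\tilde\Phi,\la\cdot\ra^{-k})\le8\pi\rho[\tilde\Phi]/(k-2).
\]
We can therefore fix $k\ge6$ and $R$ such that $|u|\le\vv^{-k}$ implies
\begin{equation}\label{Lb}
|\cL_fu|\le\tfrac14\cN\vv^{-k}\ \text{ for }|v|\ge R,\qquad|\cL_fu|\le C\nu[|u|]^{1/3}\ \text{ for all }v.
\end{equation}
The second bound comes from Lemma \ref{gain}(2).

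{\bf Step 2. Compactness.} Let $f_l\le\Phi$ and $f_l\to F$ in $L^1_{\rm loc}$. Let $u_l$ solve $(\cT+\cN)u_l=\cL_{f_l}u_l$ on $[-l,\infty)$, with $|u_l|\le\vv^{-k}$. By the averaging lemma, along a subsequence $u_l(t,x,\cdot)\rightharpoonup u(t,x,\cdot)$ for a.e.\ $(t,x)$, and $f_l\to F$ a.e. For fixed $v$, the distributions of $v_*,v',v_*'$ are absolutely continuous. Hence $\cL_{f_l}u_l\to\cL_Fu$ boundedly and a.e., and $u$ solves $(\cT+\cN)u=\cL_Fu$ for $t\in\R$.

We claim that if $u=0$, then $u_l\to0$ uniformly on bounded time intervals. Indeed, Duhamel's formula first gives $u_l\to0$ in $L^1_{\rm loc}$, so that $\nu[|u_l|]^{1/3}\to0$ in $L^5_{\rm loc}$. Used again, with \eqref{Lb} and \eqref{d2}, it gives $\nu[|u_l|]\to0$ locally uniformly. A third application proves the claim.

{\bf Step 3. A Liouville property.} Let $u$ solve $(\cT+\cN)u=\cL_Fu$ for $t\in\R$, with $|u|\le\vv^{-k}$ and with zero mass, momentum and energy. We show that $u=0$.

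Let $M=F/(1-F)$, which is a Maxwellian. When $f=F$, \eqref{pi} holds with $M$ in place of $\Phi$. Since $M'M_*'=MM_*$, we find for $|a|\le M^{3/4}$
\[
|\cL_Fa|\le C\vv^\gm M+CM^{3/4}\int BM_*^{3/4}(M_*')^{1/4}\dd\sg\dd v_*.
\]
By dominated convergence the last integral is $o(|v|^\gm)$. So the right side is at most $\cN M^{3/4}$ for $|v|\ge R_1$, for some $R_1\ge R$. Choose $C_1$ with $|u|\le C_1M^{3/4}$ on $|v|\le R_1$, and put $b=\sup\vv^k(|u|-C_1M^{3/4})_+$. Duhamel's formula from $t=-\infty$ and \eqref{Lb} give $b\le b/4$. Thus $|u|\le C_1M^{3/4}$.

With $\phi=u/(F(1-F))$, the quantity $\mathcal H(t)=\iint u\phi$ is therefore bounded, and
\[
\mathcal H'=-\frac12\int B\,\Pi^-(F)\,(\phi'+\phi_*'-\phi-\phi_*)^2.
\]
Apply Step 2 to the translates $u(\cdot-l)$. Their weak limit has zero dissipation, so it is $F(1-F)$ times a collision invariant at a.e.\ $(t,x)$. It then solves the free transport equation. By the Fourier argument in Lemma \ref{limit} it is independent of $(t,x)$, and by the conservation laws it is zero. Step 2 and the Gaussian bound now give $\mathcal H(-l)\to0$ along a subsequence. As $\mathcal H\ge0$ is nonincreasing, $u=0$.

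{\bf Step 4.} Suppose that the lemma fails for $L=l$, for every $l\in\mathbb N$. Divide $f-F$ by $N(s)$ and translate in time. We obtain $f_l,u_l$ as in Step 2 with $\sup_{0\le t\le1,\,x,\,v}\vv^k|u_l|>1/2$. By Steps 2 and 3, $u_l\to0$ uniformly for $0\le t\le1$, along a subsequence. For $|v|\ge R$, \eqref{Lb} gives $\vv^k|u_l|\le1/4+e^{-cl}$. This is a contradiction.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.} Let $f_l$ be the $n_l$-solutions converging to $f$. If $f$ is rapidly decreasing, take $f_l=f$ and $n_l=\infty$.

Suppose first that $S(f_l(t))\to0$ for every $t$. By \eqref{H} and Lemma \ref{limit}, $f=f_0$ is an equilibrium. So $f=F$ and there is nothing to prove. Otherwise, passing to a subsequence, we have $S(f_l(t))\ge S_0>0$ for all $l$ and all $t\ge t_*$, for some $t_*$.

We claim that $F$ has the form \eqref{FD}, and that for each $\vep'>0$ there is $L$ such that
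\begin{equation}\label{impl}
l\ge L,\quad s\ge t_*,\quad\int_s^{s+L}\!D(f_l)\dd t\le\frac1L\quad\Longrightarrow\quad\int_s^{s+7}\!\|f_l-F\|_{L^1}\dd t\le\vep'.
\end{equation}
Take any sequence $(l_m,s_m)$ satisfying the conditions on the left with $L=m$. Such sequences exist because $\int_0^\infty D(f_l)\dd t\le C$. By Lemma \ref{limit}, a subsequence of $f_{l_m}(s_m+\cdot)$ converges strongly to some $F_*$ of the form \eqref{FD}. By Theorem \ref{reg}, applied with $F_*$, these functions are eventually bounded by $C\vv^{-6}$ on $[6,7]$. So no energy is lost in the limit, and $F_*=F$. This proves the claim.

Along a further subsequence, the measures $D(f_l)\dd t$ converge vaguely to a finite measure $\mathfrak D$ on $[0,\infty)$. Given $\vep'$, choose $T'\ge t_*$ with $\mathfrak D([T',\infty))<1/L$. For each $s\ge T'$, \eqref{impl} then applies to all large $l$. Consequently
\[
\int_s^{s+7}\|f-F\|_{L^1}\dd t\to0\qquad(s\to\infty).
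\]
Now take for $\vep'$ the number $\vep$ of Theorem \ref{reg}, with $E_0=\|F\|_{L^1_2}$. For $s\ge T'$ and large $l$ we get $f_l\le C_k\vv^{-k}$ on $[s+6,s+7]$. Hence, for $t\ge T'+6$, $f$ has the mass, momentum and energy of $F$, and $f\le\Phi$. Here $\Phi$ is as in Lemma \ref{contr} and depends only on $B,F$.

Choose $T$ so large that Lemma \ref{contr} applies for all $s\ge T$. Iterating it gives $|f-F|\le Ce^{-2\lambda(t-T)}$, with $C,\lambda$ depending only on $B,F$. We also have $|f-F|\le\Phi$. The geometric mean of these two bounds is \eqref{decay}. \hfill$\Box$

\end{document}
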